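\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\divf}{\operatorname{div}_f}
\newcommand{\Rb}{\bar R}
\newcommand{\rr}{r_{\Rm}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title[Scalar curvature as a length scale]{Scalar curvature as the length scale of the K\"ahler--Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

To understand a singularity of Ricci flow, one must know how the curvatures that become large are related to one another. In real dimension three, the scalar curvature governs all the others. The pinching estimate of Hamilton \cite{Ham} and Ivey \cite{Ivey} bounds the curvature tensor in terms of $R$. Where $R$ is large, Perelman \cite{P} proved that $|\nabla R|\leq CR^{3/2}$ and $|\partial_tR|\leq CR^2$. So the value of $R$ at a single point controls the flow on a parabolic neighborhood of radius comparable to $R^{-1/2}$.

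\smallskip

For K\"ahler--Ricci flow in higher dimensions, the obvious substitutes for pinching fail. Knopf \cite{K} showed that non-negative Ricci curvature is not preserved, even on surfaces. He also noted that the solitons of \cite{FIK} should keep it from being \emph{attractive}, that is, from holding on all singularity models. M\'aximo \cite{M1,M2} established both failures on compact surfaces. Z.~Zhang \cite{Z2} proved that no lower Ricci bound survives a singularity at which the volume stays positive. Nor does $R$ control the full curvature tensor: the Fano flows of Li, Tian, and Zhu \cite{LTZ} are of Type II, although $R\leq C/(T-t)$ along them by Perelman's estimates \cite{ST}. One may still ask whether $R^{-1/2}$ is a length scale, and whether $R$ controls the \emph{size} of the Ricci tensor at that scale.

The known results concern blow-up, or comparison with $1/(T-t)$. Scalar curvature is unbounded at every finite-time singularity of a compact K\"ahler--Ricci flow \cite{Z1}, and in fact near every singular point \cite{CT}. If the full curvature is of Type I, then $R$ blows up at the Type I rate at each singular point \cite{EMT}. Tian and Z.-L.~Zhang \cite{TZ} bounded the Ricci curvature of normalized Fano flows in $L^4$. Very recently, Jian and Song \cite[Theorem 1.1]{JS1} proved that every compact K\"ahler--Ricci flow with finite maximal time $T$ satisfies
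\begin{equation}
|R|\leq\frac{C}{T-t}.\label{JS}
\end{equation}
(See \cite{JS2} for geometric consequences and \cite{LZ} for solitons.) These results do not describe the points where $R\ll1/(T-t)$. Smallness of $R$ at one point only makes the Ricci tensor small in $L^2$ nearby. The resulting Ricci-flat limits can be singular, and large curvature could be hidden near their singular sets.

\smallskip

In this paper we show that $R^{-1/2}$ is a length scale in every dimension, with no assumption on the initial metric. We write the flow as $\partial_tg=-2\Rc$. Let $\rr(x,t)$ be the supremum of all $r$ such that $|\Rm|\leq r^{-2}$ on the part of $B_t(x,r)\times[t-r^2,t]$ where the flow is defined, and put
\[
P(x,t,r)=\{(y,t'):t-r^2\leq t'\leq t,\ d_{t'}(x,y)<r\}.
\]

\begin{theorem}
\label{Main}Let $g(t)$, $0\leq t<T<\infty$, be a maximal K\"ahler--Ricci flow on a compact connected manifold $M$ of complex dimension $n$. There is a constant $\kappa>0$ such that $\Rb=R+\kappa$ is positive and $\rho=\Rb^{-1/2}$ has the following properties. The constants depend on $g(0)$.
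\begin{enumerate}[(a)]
\item For all $x,y\in M$ and $t,t'\in[0,T)$,
\[
|\rho(x,t)-\rho(y,t')|\leq C\bigl(d_t(x,y)+|t-t'|^{1/2}\bigr).
\]
In particular, $|\nabla R|\leq C\Rb^{3/2}$.
\item For every $\theta\in(0,1)$, one has $|\Rc|\leq C_\theta\Rb\,(1+\rho/\rr)^{\theta}$ on $M\times[0,T)$.
\item There is $c>0$ such that for all $p\in[1,\infty)$, $x\in M$, and $t\geq T/2$,
\[
r^{-2n-2}\int_{P(x,t,r)}|\Rc|^p\,dV\,dt'\leq C_p\,\Rb(x,t)^p,\qquad\text{where }r=c\rho(x,t).
\]
\end{enumerate}
\end{theorem}

Part (a) extends Perelman's gradient estimate to all compact K\"ahler--Ricci flows with a finite-time singularity. Part (c) says that the cone $|\Rc|\leq CR$ is attractive in every $L^p$ average. Together with (\ref{JS}), the theorem determines the blow-up rate of scalar curvature at every point, and it restricts the possible singularity models. Let $\Sigma\subset M$ be the singular set, which by \cite{CT} consists of the points having no neighborhood on which $R$ stays bounded.

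\begin{corollary}
\label{Cor}There is a continuous function $\rho_T\geq0$ on $M$, with zero set $\Sigma$, such that
\[
\frac{c}{T-t+\rho_T(x)^2}\leq\Rb(x,t)\leq\frac{C}{T-t+\rho_T(x)^2}
\qquad\text{and}\qquad
\Rb(x,t)\geq\frac{c}{T-t+d_t(x,\Sigma)^2}.
\]
Every connected smooth blow-up limit of the flow, complete or not, either is Ricci-flat or has $R>0$ with $R^{-1/2}$ satisfying \textup{(a)}.
\end{corollary}

Thus (\ref{JS}) is sharp at every singular point, whether or not the singularity is of Type I.

Theorem \ref{Main} follows from (\ref{JS}) and a local result with uniform constants. Fix $n$ and $Y,A\geq1$. Call a compact connected K\"ahler--Ricci flow on $[-1/\eps,T)$, with $T>0$ and a marked point $x_0$, \emph{$\eps$-normalized} if Perelman's entropy satisfies $\mu(g(t),\tau)\geq-Y$ for all $t$ and all $\tau\leq1/\eps$, and if for some constant $\kappa>0$ the function $\Rb=R+\kappa$ satisfies
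\begin{equation}
\frac\kappa2\leq\Rb\leq\frac{A}{T-t}\qquad\text{and}\qquad\Rb(x_0,0)\leq\eps.\label{norm}
\end{equation}

\begin{theorem}
\label{Local}There are positive constants $\eps,c,C$ depending only on $n,Y,A$, and constants $C_\theta$ depending also on $\theta\in(0,1)$, such that every $\eps$-normalized flow satisfies
\begin{enumerate}[(i)]
\item $\Rb(x,t)\leq C$ whenever $d_0(x,x_0)\leq c$, $|t|\leq c$, and $t<T$;
\item $|\nabla R|(x_0,0)\leq C$; and
\item $|\Rc|(x_0,0)\leq C_\theta\,(1+1/\rr(x_0,0))^{\theta}$.
\end{enumerate}
\end{theorem}

The essential point is that $T$ may be arbitrarily small. Our main idea is to evolve a smooth section $s$ of a power of the canonical bundle by the heat equation. Where $|s|$ is close to $1$, the section plays the role of a Ricci potential and bounds $R$. Conversely, $1-|s|^2$ is bounded by the heat potential of $\Rb$, with no dependence on the full curvature. These two estimates close up.

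Section \ref{Review} collects the heat kernel estimates we need. Section \ref{Sections} proves the two estimates just described, and Section \ref{Initial} constructs initial data for $s$. In Section \ref{Persist} we show that $s$ does not vanish near $x_0$. Section \ref{Ricci} finishes the proof of Theorem \ref{Local}, and Section \ref{Global} deduces Theorem \ref{Main} and Corollary \ref{Cor}.

\begin{remark}
The K\"ahler condition is needed. There are closed Ricci flows in high dimensions with bounded scalar curvature whose full curvature blows up like a power of $T-t$ \cite{OAI}. For these, \textup{(b)} would give $|\Rc|\leq C(T-t)^{-1/2}$. But $\limsup\,(T-t)\max|\Rc|>0$ at any singular time \cite{W}.
\end{remark}

\begin{remark}
We do not prove \textup{(b)} with $\theta=0$, which would make $|\Rc|\leq CR$ attractive in the pointwise sense.
\end{remark}

\section{Heat kernels along the flow\label{Review}}

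Write $\square=\partial_t-\Delta$, and call $u$ \emph{caloric} if $\square u=0$. Let $K$ be the heat kernel. Each base point $(x,t)$ determines probability measures
\[
d\nu_\tau=K(x,t;\cdot,t-\tau)\,dV=(4\pi\tau)^{-n}e^{-f}\,dV,\qquad\tau>0.
\]
Anything integrated against $\nu_\tau$ is evaluated at time $t-\tau$. One has
\begin{equation}
\frac{d}{d\tau}\int w\,d\nu_\tau=-\int\square w\,d\nu_\tau.\label{dual}
\end{equation}

Let $u$ be caloric on $M\times[t',t]$. Then $\max|\nabla u|$ is non-increasing, and $|\nabla u|\leq(t-t')^{-1/2}\max|u|$ at time $t$. If $0<u\leq L$, then by \cite{QZ},
\begin{equation}
\sqrt{\log(L/u(\cdot,t))}\ \text{ is }(t-t')^{-1/2}\text{-Lipschitz}.\label{loglip}
\end{equation}
If $|\nabla u|\leq1$, then $\square e^{\lambda u}\geq-\lambda^2e^{\lambda u}$. So (\ref{dual}) and Markov's inequality give
\begin{equation}
\nu_\tau\{u\geq u(x,t)+h\}\leq e^{-h^2/4\tau},\qquad h>0.\label{tail}
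\end{equation}
We also use Perelman's Harnack inequality \cite[\S9]{P},
\begin{equation}
\tau(2\Delta f-|\nabla f|^2+R)+f-2n\leq0,\label{harnack}
\end{equation}
and the logarithmic Sobolev inequality of Hein and Naber \cite{HN},
\begin{equation}
\int w^2\log w^2\,d\nu_\tau\leq4\tau\int|\nabla w|^2\,d\nu_\tau\qquad\text{if }\int w^2\,d\nu_\tau=1.\label{lsi}
\end{equation}

From here through Section \ref{Ricci}, the flow is $\eps$-normalized. Note that $\kappa\leq2\eps$. Decreasing $T$ preserves (\ref{norm}), so we assume $T\leq1$. Constants depend only on $n,Y,A$ and the parameters indicated, never on $\eps$ or $T$. We choose $\eps$ last, and consider only times $t\geq-1/(2\eps)$.

Put $S=\Rc+\nabla^2f-g/(2\tau)$. Perelman's entropy formula gives
\begin{equation}
\int_0^1\tau\int|S|^2\,d\nu_\tau\,d\tau\leq Y/2.\label{entropy}
\end{equation}
By Bamler \cite[Proposition 3.12, Theorem 7.2]{B1}, there is a point $z$ with $\int d(z,\cdot)^2\,d\nu_\tau\leq C\tau$ and $K(x,t;\cdot,t-\tau)\leq C\tau^{-n}e^{-d(z,\cdot)^2/C\tau}$. Since $R(x,t-\tau)\leq A/\tau$, Perelman's reduced distance bound along the constant curve gives $K(x,t;x,t-\tau)\geq c\tau^{-n}$. Hence $d(x,z)\leq C\sqrt\tau$, as observed in \cite[Lemma 4.1]{JS2}. Thus
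\begin{equation}
K(x,t;\cdot,t-\tau)\leq C\tau^{-n}\qquad\text{and}\qquad\int d(x,\cdot)\,d\nu_\tau\leq C\sqrt\tau.\label{moment}
\end{equation}
In particular, a caloric function with $|\nabla u|\leq1$ satisfies
\begin{equation}
|u(x,t)-u(x,t')|\leq C|t-t'|^{1/2}.\label{holder}
\end{equation}

For $t\leq-\gamma<0$ we have $|R|\leq A/\gamma$. So the distance distortion estimates of Bamler and Q.~Zhang \cite[Theorem 1.1, Corollary 1.2]{BZ} give
\begin{equation}
d_t(x,y)\leq C(\gamma)\bigl(1+d_{t'}(x,y)\bigr),\qquad t,t'\in[-3,-\gamma].\label{distort}
\end{equation}
Their Gaussian bound \cite[Theorem 1.4]{BZ} gives $K(x,-\frac12;y,t')\geq ce^{-Cd_{t'}(x,y)^2}$ for $t'\in[-3,-1]$. Combining it with the semigroup property, (\ref{moment}), and (\ref{distort}), we get
\begin{equation}
K(x_0,0;y,t')\geq c(D)\qquad\text{if }t'\in[-3,-1]\text{ and }d_{t'}(x_0,y)\leq D.\label{lower}
\end{equation}

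Finally, for $r\leq c\eps^{-1/2}$ and $-r^2\leq t\leq0$,
\begin{equation}
\Vol B_t(x_0,r)\leq Cr^{2n}\qquad\text{and}\qquad\int_{P(x_0,0,r)}\rr^{-3}\,dV\,dt\leq Cr^{2n-1}.\label{codim}
\end{equation}
The first bound is \cite[Theorem 8.1]{B1}. The second is Bamler's integral curvature estimate \cite[\S2]{B2}. Under a lower entropy bound, that estimate gives the scale-invariant bound for $\int\rr^{-q}$, for any $q<4$, over a $P^*$-parabolic ball. It applies because $P(x_0,0,r)\subset P^*(x_0,0;Cr)$ by (\ref{moment}).

\section{Pluricanonical sections and the heat equation\label{Sections}}

Let $m\geq1$. Give $K_M^m$ the Hermitian metric induced by $g(t)$ and its Chern connection. Define $D_t=\partial_t+\frac m2R$ on sections and $(D_t\xi)_a=\partial_t\xi_a+R_{ab}\xi_b$ on $1$-forms, where $a,b$ refer to a real orthonormal frame. Then $D_t$ is compatible with the metrics. On these bundles, $\square$ means $D_t-\Delta$. For functions, $\square\,dh=d\,\square h$.

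Write $[\nabla_a,\nabla_b]s=\sqrt{-1}F_{ab}s$. A holomorphic coordinate frame has squared length proportional to $(\det g_{i\bar\jmath})^{-m}$, so
\[
[\nabla_i,\nabla_{\bar\jmath}]=-mR_{i\bar\jmath}\qquad\text{and}\qquad[\partial_t+\tfrac m2R,\nabla_i]=\tfrac m2\partial_iR.
\]
Thus $|F|=m|\Rc|$. By the contracted Bianchi identity, the second formula says that
\[
D_t\nabla_as=\nabla_aD_ts+R_{ab}\nabla_bs-\sqrt{-1}(\nabla_bF_{ab})s.
\]
Commuting spatial derivatives gives
\[
\nabla_a\Delta s=\Delta\nabla_as-R_{ab}\nabla_bs+2\sqrt{-1}F_{ab}\nabla_bs+\sqrt{-1}(\nabla_bF_{ab})s.
\]

Now let $t_1\in[-2,-1]$, and let $s$ be a smooth solution of $\square s=0$ on $M\times[t_1,T)$ with $|s|\leq1$ initially, hence always. The derivatives of $F$ cancel, leaving
\begin{equation}
\square\nabla_as=2\sqrt{-1}F_{ab}\nabla_bs.\label{grad}
\end{equation}
With $v=1-|s|^2$, we therefore have
\begin{equation}
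\square v=2|\nabla s|^2\qquad\text{and}\qquad\square|\nabla s|^2\leq-2|\nabla^2s|^2+4|F||\nabla s|^2.\label{bochner}
\end{equation}
Define $\psi\geq0$ by
\[
\square\psi=\Rb,\qquad\psi(\cdot,t_1)=0.
\]
The first estimate shows that $s$ keeps its length as long as $\psi$ is small.

\begin{lemma}
\label{Length}For any base point $(x,t)$ with $\tau_0=t-t_1>0$,
\[
v(x,t)\leq\int\bigl(v+12|\nabla s|^2\bigr)\,d\nu_{\tau_0}+C_0m^2\psi(x,t),
\]
where $C_0$ is independent of $m$.
\end{lemma}

\begin{proof}
Multiply (\ref{harnack}) by $w^2$ and integrate by parts against $\nu_\tau$. This gives
\[
\tau\int w^2(|\nabla f|^2+R)\,d\nu_\tau+\int(f-2n)w^2\,d\nu_\tau\leq4\tau\int w\langle\nabla w,\nabla f\rangle\,d\nu_\tau.
\]
Here $R\geq-1$ and $\tau\leq3$, while $f\geq-C$ by (\ref{moment}). Hence
\begin{equation}
\int w^2|\nabla f|^2\,d\nu_\tau\leq\int\Bigl(16|\nabla w|^2+\frac C\tau w^2\Bigr)d\nu_\tau.\label{hardy}
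\end{equation}
Because $|s|\leq1$, another integration by parts gives
\[
\int|\nabla s|^4\,d\nu_\tau\leq\int|\nabla s|^2\bigl(C|\nabla^2s|+|\nabla s||\nabla f|\bigr)\,d\nu_\tau.
\]
By Cauchy--Schwarz and (\ref{hardy}) with $w=|\nabla s|$,
\begin{equation}
\int|\nabla s|^4\,d\nu_\tau\leq C_1\int\bigl(|\nabla^2s|^2+\tau^{-1}|\nabla s|^2\bigr)\,d\nu_\tau.\label{gn}
\end{equation}

Put $E(\tau)=\int|\nabla s|^2\,d\nu_\tau$ and $e(\tau)=\int|\Rc|^2\,d\nu_\tau$. Use $4|F||\nabla s|^2\leq|\nabla s|^4/(2C_1)+8C_1|F|^2$ in (\ref{bochner}). Then (\ref{dual}) and (\ref{gn}) yield $-E'\leq E/(2\tau)+8C_1m^2e$, so that
\[
\sqrt\tau E(\tau)\leq\sqrt{\tau_0}E(\tau_0)+8C_1m^2\int_\tau^{\tau_0}\sqrt\sigma\,e(\sigma)\,d\sigma.
\]
Dividing by $\sqrt\tau$ and integrating, we obtain
\[
\int_0^{\tau_0}E\,d\tau\leq2\tau_0E(\tau_0)+16C_1m^2\int_0^{\tau_0}\tau e(\tau)\,d\tau.
\]
Since $\square\Rb=2|\Rc|^2$, we have $2e=-\frac d{d\tau}\int\Rb\,d\nu_\tau$. As $\Rb>0$, it follows that
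\[
2\int_0^{\tau_0}\tau e\,d\tau\leq\int_0^{\tau_0}\!\int\Rb\,d\nu_\tau\,d\tau=\psi(x,t).
\]
The lemma follows, because $v(x,t)=\int v\,d\nu_{\tau_0}+2\int_0^{\tau_0}E\,d\tau$ and $\tau_0\leq3$.
\end{proof}

The second estimate is a local version of Perelman's bound for $R$ in terms of a Ricci potential \cite{ST}. Wherever $|s|\geq1/2$, the definition of $F$ gives $|\Rc|\leq|F|\leq4|\nabla^2s|$. There, (\ref{bochner}) implies
\begin{equation}
\square|\nabla s|^2\leq-|\nabla^2s|^2+64|\nabla s|^4.\label{good}
\end{equation}

\begin{lemma}
\label{Interior}Let $\varphi\leq B$ be a smooth function on $M\times[-\frac12,t_*]$ with $|\nabla\varphi|\leq1$ and $\square\varphi\leq0$. If $v\leq1/128$ on $\{\varphi\geq0\}$, then
\[
|\nabla s|^2+\Rb\leq C(B)\varphi^{-2}\qquad\text{on }\{\varphi>0,\ t\geq-\tfrac14\}.
\]
\end{lemma}

\begin{proof}
On $\{\varphi\geq0\}$, set $Q=|\nabla s|^2+\Rb/64$, $w=v+1/128$, and $H=Q/w$. By (\ref{good}), $\square Q\leq-|\Rc|^2/32+64|\nabla s|^4$. Since $w\leq1/64$, we have $64|\nabla s|^4\leq|\nabla s|^2H$. Therefore
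\[
w\,\square H=\square Q-2|\nabla s|^2H+2\langle\nabla w,\nabla H\rangle\leq-\tfrac1{32}|\Rc|^2-64|\nabla s|^4+2\langle\nabla w,\nabla H\rangle.
\]
Now $|\Rc|^2\geq c\Rb^2-C$ and $|\nabla w|\leq2|\nabla s|$, so
\[
\square H\leq-cH^2+C+C\sqrt H|\nabla H|.
\]
At a positive maximum of $(t+\frac12)\varphi^2H$ on $\{\varphi\geq0\}$, one has $\nabla H=-2H\nabla\varphi/\varphi$ and
\[
0\leq\frac H{t+1/2}-cH^2+C+\frac{CH^{3/2}}\varphi+\frac{6H}{\varphi^2}.
\]
Thus $H\leq C(1+(t+\frac12)^{-1}+\varphi^{-2})$ at that point, and the maximum is at most $C(B)$.
\end{proof}

\section{An almost parallel initial section\label{Initial}}

Near $x_0$, the canonical bundle is almost flat outside a set of small capacity. We remove its holonomy by passing to a bounded power, a device borrowed from Donaldson and Sun \cite{DS}.

\begin{lemma}
\label{Start}Given $D\geq2$ and $\beta>0$, there is $m_0=m_0(D,\beta)$ such that the following holds for all sufficiently small $\eps$. There exist $t_1\in[-2,-1]$, an integer $1\leq m\leq m_0$, and a Lipschitz section $\sigma$ of $K_M^m$ such that, at time $t_1$,
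\[
|\sigma|\leq1\qquad\text{and}\qquad\int_{B(x_0,D)}\bigl(1-|\sigma|^2+|\nabla\sigma|^2\bigr)\,dV\leq\beta.
\]
\end{lemma}

\begin{proof}
By (\ref{codim}), there is $t_1\in[-2,-1]$ at which $\int_B\rr^{-3}\,dV\leq C(D)$, where $B=B(x_0,D)$. We work at this time. For $\delta\in(0,1)$, let
\[
G=\{y\in B:\rr(y,t_1)>\delta\}\qquad\text{and}\qquad\chi=\bigl(1-4d(\cdot,G)/\delta\bigr)_+.
\]
Then $\Vol(B\setminus G)\leq C(D)\delta^3$, so $\int_B(1-\chi^2+2|\nabla\chi|^2)\,dV\leq C(D)\delta$. Fix $\delta$ to make this at most $\beta/2$. In the rest of the proof, constants may depend on $D$ and $\delta$.

With base point $(x_0,0)$, equation (\ref{dual}) gives $2\int_0^3\!\int|\Rc|^2\,d\nu_\tau\,d\tau\leq\eps$. By (\ref{distort}) and (\ref{lower}), the integral of $|\Rc|^2$ over $B(y,\delta)\times[t_1-\delta^2,t_1]$ is therefore at most $C\eps$ for each $y\in G$. The curvature is bounded on this cylinder, so Shi's derivative estimates and Perelman's no local collapsing theorem apply. It follows that $|\Rc|\leq\eps'$ on the $\delta/2$-neighborhood of $G$, where $\eps'\to0$ as $\eps\to0$. Moreover, the injectivity radius there is at least $20a$, for some constant $a\leq\delta/50$.

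Let $y_1,\dots,y_N$ be a maximal $a$-separated subset of $\operatorname{supp}\chi$. Then $N\leq C$ by (\ref{codim}). On $B(y_i,10a)$, let $e_i$ be a unit section of $K_M$ that is parallel along radial geodesics. Then $|\nabla e_i|\leq C\eps'$. So whenever $B(y_i,2a)$ meets $B(y_j,2a)$, there is a unit complex number $c_{ij}$ with
\[
|e_j-c_{ij}e_i|\leq C\eps'\qquad\text{on }B(y_i,2a).
\]
Given $\beta'>0$, Dirichlet's theorem on simultaneous approximation provides $1\leq m\leq m_0$ such that $|c_{ij}^m-1|\leq\beta'$ for all such pairs. Here $m_0$ depends only on $\beta'$ and the bound for $N$.

Choose a partition of unity $\{\phi_i\}$ on $\operatorname{supp}\chi$, subordinate to the balls $B(y_i,2a)$, with $|\nabla\phi_i|\leq C$. The section $\tilde\sigma=\sum\phi_ie_i^m$ has $|\tilde\sigma|\leq1$. On $B(y_i,2a)\cap\operatorname{supp}\chi$ it equals $e_i^m+\sum_j\phi_j(e_j^m-e_i^m)$. Hence
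\[
1-|\tilde\sigma|+|\nabla\tilde\sigma|\leq C(\beta'+m_0\eps').
\]
If we choose first $\beta'$ and then $\eps$ small, $\sigma=\chi\tilde\sigma$ has the required properties.
\end{proof}

\section{Persistence of the section under the flow\label{Persist}}

The bound $\Rb\leq A/(T-t)$ alone allows $\psi$ to diverge logarithmically as $t\to T$. We now use Lemma \ref{Interior} on a slowly shrinking region to exclude this near $x_0$.

\begin{proposition}
\label{Key}There is $\gamma>0$ such that the following holds if $\eps$ is small enough. On $M\times[-\frac14,\min\{T,\gamma\})$, there exist a caloric function $u$ with $|\nabla u|\leq1$ and $u(x_0,0)\leq0$, and a solution of $\square s=0$ in some $K_M^m$, such that
\[
\tfrac12\leq|s|\leq1\quad\text{and}\quad|\nabla s|^2+\Rb\leq C\qquad\text{on }\{u<1\}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $u$ and $s$.} Apply Lemma \ref{Start}, with $D$ and $\beta$ to be fixed shortly. Let $u$ be caloric with $u(\cdot,t_1)=d_{t_1}(x_0,\cdot)$. Then $u\geq0$ and $|\nabla u|\leq1$. By (\ref{moment}), $u(x_0,0)\leq b$ for a constant $b\geq1$ independent of $D$ and $\beta$. Put
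\[
\Omega_0=\{u\leq b+4,\ t\geq-\tfrac12\}\qquad\text{and}\qquad s_0=\min\{1,(D-d_{t_1}(x_0,\cdot))_+\}\,\sigma.
\]
Take a base point $(x,t)\in\Omega_0$, and let $\tau_0=t-t_1\geq1/2$. The density of $\nu_{\tau_0}$ is at most $C$. By Markov's inequality, its mass outside $B(x_0,D-1)$ is at most $(b+4)/(D-1)$. So
\[
\int\bigl(1-|s_0|^2+12|\nabla s_0|^2\bigr)\,d\nu_{\tau_0}\leq C\beta+\frac{25(b+4)}{D-1}.
\]
Fix $D$ and $\beta$ so that the right side is less than $1/256$. This fixes $m_0$. The bound $1/256$ persists when $s_0$ is replaced by a smooth section of length at most $1$ that is close enough to it in $W^{1,2}$. Let $s$ solve $\square s=0$ with this initial value. By Lemma \ref{Length}, with $\psi_*=1/(256C_0m_0^2)$,
\begin{equation}
v\leq1/128\quad\text{at all points of }\Omega_0\text{ where }\psi\leq\psi_*.\label{implic}
\end{equation}
Fix $\lambda\in(0,\frac12]$ with $4A\lambda\leq\psi_*$. Let $\gamma\leq1/4$ be a constant to be chosen in Step 3, and replace $T$ by $\min\{T,\gamma\}$. By (\ref{norm}), $\psi\leq L:=A\log(3/\gamma)$ for $t\leq-\gamma$.

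\smallskip

\emph{Step 2: early times.} We claim that if $\eps$ is small in terms of $\lambda$ and $\gamma$, then
\begin{equation}
\psi\leq2A\lambda\qquad\text{on }\Omega_0\cap\{t\leq-\gamma\}.\label{early}
\end{equation}
Let $(x,t)$ lie in this set, and put $t'=t-\lambda(T-t)>t_1$. Let $U$ be caloric with $U(\cdot,t')=\psi(\cdot,t')$. Then $0<U\leq L$, and $\psi(x,t)\leq U(x,t)+A\lambda$ by (\ref{norm}). Since $\square\Rb\geq0$,
\[
U(x_0,0)\leq\psi(x_0,0)\leq2\Rb(x_0,0)\leq2\eps.
\]
Markov's inequality for the kernel based at $(x_0,0)$ now gives a point $x'$ with $U(x',t)\leq8\eps$ and $u(x',t)\leq4b$. By (\ref{holder}), both $x$ and $x'$ lie within a bounded distance of $x_0$ at time $t_1$. Hence $d_t(x,x')\leq C(\gamma)$ by (\ref{distort}). Because $t-t'\geq\lambda\gamma$, estimate (\ref{loglip}) gives
\[
\sqrt{\log(L/U(x,t))}\geq\sqrt{\log(L/8\eps)}-C(\gamma)/\sqrt{\lambda\gamma}.
\]
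So $U(x,t)\leq A\lambda$ for small $\eps$, which proves (\ref{early}).

\smallskip

\emph{Step 3: late times.} Define
\[
a(t)=b+2+(T-t)^{1/4},\qquad\varphi=a(t)-u,\qquad\Omega=\{\varphi\geq0,\ t\geq-\tfrac12\}\subset\Omega_0.
\]
We claim that $\psi<\psi_*$ on $\Omega$. If not, there is a point $(x,t_*)\in\Omega$ with $\psi(x,t_*)=\psi_*$ and $t_*$ minimal. By (\ref{early}), $t_*>-\gamma$. By (\ref{implic}) and Lemma \ref{Interior}, $\Rb\leq C\varphi^{-2}$ wherever $\varphi>0$ and $-\gamma\leq t\leq t_*$. Take $(x,t_*)$ as base point, and put $\tau_1=t_*+\gamma\leq2\gamma$. Then
\[
\psi_*=\int\psi\,d\nu_{\tau_1}+\int_0^{\tau_1}\!\int\Rb\,d\nu_\tau\,d\tau.
\]
Since $u(x,t_*)\leq b+3$, estimates (\ref{early}) and (\ref{tail}) bound the first term by $2A\lambda+Le^{-1/8\gamma}$. In the second term, the range $\tau\leq\lambda(T-t_*)$ contributes at most $A\lambda$. For larger $\tau$, set
\[
h=\tfrac12\bigl(a(t_*-\tau)-a(t_*)\bigr)\geq\tfrac18\tau(T-t_*+\tau)^{-3/4}\geq c(\lambda)\tau^{1/4}.
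\]
At time $t_*-\tau$, we have $\Rb\leq Ch^{-2}$ on $\{\varphi\geq h\}$ and $\Rb\leq A/\tau$ everywhere. By (\ref{tail}), the set $\{\varphi<h\}=\{u>a(t_*)+h\}$ has $\nu_\tau$-measure at most $4\tau/h^2$. So $\int\Rb\,d\nu_\tau\leq Ch^{-2}\leq C(\lambda)\tau^{-1/2}$. Altogether,
\[
\psi_*\leq3A\lambda+A\log(3/\gamma)e^{-1/8\gamma}+C(\lambda)\sqrt\gamma.
\]
We fix $\gamma$ so small that this is false, and then fix $\eps$ as required by Lemma \ref{Start} and Step 2. The claim follows.

By (\ref{implic}), $v\leq1/128$ on all of $\Omega$. Lemma \ref{Interior} then bounds $|\nabla s|^2+\Rb$ on $\{u<b+1,\ t\geq-\frac14\}$, where $\varphi>1$. Replacing $u$ by $u-b$ finishes the proof.
\end{proof}

Part (i) of Theorem \ref{Local} follows from Proposition \ref{Key} and (\ref{holder}).

\section{The Ricci tensor at small scales\label{Ricci}}

The section $s$ provides a bounded primitive of the Ricci form on $\{u<1\}$. We shall estimate its weighted $L^2$ distance from the exact forms. Jian and Song \cite{JS1} use the analogous distance from closed forms to prove (\ref{JS}); see also \cite{LZ}. Our aim is an almost sharp decay rate for this distance. It comes from the following spectral gap, which is a weighted relative of the gap used by Chiu \cite{C} on Ricci-flat cones. Write $\divf X=\operatorname{div}X-\langle\nabla f,X\rangle$.

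\begin{lemma}
\label{Gap}For each $\theta\in(0,1)$, there is $\delta>0$ with the following property. If $\tau^2\int|S|^2\,d\nu_\tau\leq\delta^2$, then every smooth $1$-form $\zeta$ with $\divf\zeta=0$ satisfies
\[
2\tau\int|\nabla\zeta|^2\,d\nu_\tau\geq(1-\theta)\int|\zeta|^2\,d\nu_\tau.
\]
\end{lemma}

\begin{proof}
By scaling, assume that $\tau=1$ and $\int|\zeta|^2\,d\nu=1$. We may also assume that $\int|\nabla\zeta|^2\,d\nu\leq1$. For any Lipschitz $1$-form $X$, integration by parts gives
\[
\int(\Rc+\nabla^2f)(X,X)\,d\nu=\int\bigl((\divf X)^2-\nabla_aX_b\nabla_bX_a\bigr)\,d\nu.
\]
Let $\beta\in(0,1)$ and $L>1$. Let $\phi(r)$ equal $1$ for $r\leq L$, vanish for $r\geq Le^{1/\beta}$, and be affine in $\log r$ in between. The form $X=\phi(|\zeta|)\zeta$ satisfies
\[
|X|\leq Le^{1/\beta},\qquad|\nabla X|\leq(1+\beta)|\nabla\zeta|,\qquad|\divf X|\leq\beta|\nabla\zeta|.
\]
By (\ref{lsi}) with $w=|\zeta|$, we have $\int_{\{|\zeta|>L\}}|\zeta|^2\,d\nu\leq5/\log L^2$. Since $\Rc+\nabla^2f=\frac12g+S$, we conclude that
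\[
\frac12\Bigl(1-\frac5{\log L^2}\Bigr)-\delta L^2e^{2/\beta}\leq(1+4\beta)\int|\nabla\zeta|^2\,d\nu.
\]
Now choose $\beta$ small, $L$ large, and finally $\delta$ small.
\end{proof}

\begin{proposition}
\label{Morrey}Let $u$ be as in Proposition \ref{Key}, and let $\theta\in(0,1)$. For any base point $(x,t)$ with $u(x,t)\leq\frac12$ and $-\frac18\leq t\leq0$,
\[
\int_0^\tau\!\int_{\{u<3/4\}}|\Rc|^2\,d\nu_\sigma\,d\sigma\leq C_\theta\tau^{1-\theta},\qquad0<\tau\leq\tfrac18.
\]
\end{proposition}

\begin{proof}
On $\{u<1\}$, write $\nabla s=\Theta s$ and $\eta=\operatorname{Im}\Theta$. Then $\nabla_a\Theta_b-\nabla_b\Theta_a=\sqrt{-1}F_{ab}$. By (\ref{grad}),
\[
\square\Theta_a=2\Theta_b\nabla_b\Theta_a+2\sqrt{-1}F_{ab}\Theta_b=\nabla_a(\Theta_b\Theta_b).
\]
So $d\eta=F$ and $\square\eta=dq$, where $q=\operatorname{Im}(\Theta_b\Theta_b)$. Both $\eta$ and $q$ are bounded, and $|\nabla\eta|\leq C(1+|\nabla^2s|)$.

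All cutoffs denoted by $\chi$ or $\chi_i$ below are fixed smooth functions of $u$ with values in $[0,1]$. Thus $|\nabla\chi|+|\square\chi|\leq C$. Let $\chi=1$ for $u\leq\frac34$ and $\chi=0$ for $u\geq\frac78$. Let $\chi_1$ be supported in $\{\frac58<u<1\}$ and equal $1$ for $\frac34\leq u\leq\frac78$. The global $1$-form $\xi=\chi\eta$ satisfies
\[
\square\xi=d(\chi q)+J,\qquad|J|\leq C\chi_1(1+|\nabla^2s|).
\]
By (\ref{good}),
\[
\square(\chi_1^2|\nabla s|^2)\leq-\tfrac12\chi_1^2|\nabla^2s|^2+C\,\mathbf 1_{\{u\geq5/8\}},
\]
while $\nu_\tau\{u\geq\frac58\}\leq e^{-1/256\tau}$ by (\ref{tail}). Let $j(\tau)$ be the norm of $J$ in $L^2(\nu_\tau)$. Then (\ref{dual}) gives $\int_0^\tau j^2\,d\sigma\leq Ce^{-1/256\tau}$. Summing over dyadic intervals, we get
\begin{equation}
\int_0^{1/8}\tau^{-1}j(\tau)\,d\tau\leq C.\label{source}
\end{equation}

Define
\[
N(\tau)=\min_h\int|\xi-dh|^2\,d\nu_\tau\leq C.
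\]
The minimizer $\zeta=\xi-dh$ is determined by the elliptic equation $\divf\zeta=0$ and is smooth in space and time. It is orthogonal to exact forms, and $\square\zeta=d(\chi q-\square h)+J$. So (\ref{dual}) gives
\begin{equation}
N'=2\int|\nabla\zeta|^2\,d\nu_\tau-2\int\langle\zeta,J\rangle\,d\nu_\tau\geq2\int|\nabla\zeta|^2\,d\nu_\tau-Cj.\label{N}
\end{equation}
Let $\mathcal G$ be the set of $\tau\in(0,\frac18]$ at which the hypothesis of Lemma \ref{Gap} holds. By (\ref{entropy}), its complement in $(0,\frac18]$ has measure at most $Y/(2\delta^2)$ with respect to $d\tau/\tau$. Thus the function
\[
I(\tau)=\exp\Bigl((1-\theta)\int_{\mathcal G\cap[\tau,1/8]}\frac{d\sigma}\sigma\Bigr)
\]
lies between $c_\theta\tau^{\theta-1}$ and $\tau^{-1}$. Lemma \ref{Gap} and (\ref{N}) show that $(IN)'\geq-CIj$ almost everywhere. By (\ref{source}), $IN$ is bounded, so $N(\tau)\leq C_\theta\tau^{1-\theta}$. Integrating (\ref{N}) now yields
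\[
\int_0^\tau\!\int|\nabla\zeta|^2\,d\nu_\sigma\,d\sigma\leq C_\theta\tau^{1-\theta}.
\]
On $\{u<\frac34\}$ we have $F=d\zeta$, hence $|\Rc|\leq2|\nabla\zeta|$.
\end{proof}

We can now prove part (ii) of Theorem \ref{Local}. Let $\chi_2=1$ for $u\leq\frac18$ and $\chi_2=0$ for $u\geq\frac14$. Put $\tau_k=2^{-k}/8$ for $k\geq0$, and solve
\[
\square V_k=2\chi_2|\Rc|^2,\qquad V_k(\cdot,-\tau_k)=0.
\]
By the maximum principle, $V_k$ attains its maximum over $M\times[-\tau_k,0]$ in $\{u\leq\frac14\}$. Proposition \ref{Morrey} with $\theta=\frac14$ therefore gives $0\leq V_k\leq C\tau_k^{3/4}$. The difference $V_k-V_{k+1}$ is caloric on $M\times[-\tau_{k+1},0]$, so its gradient at time $0$ is at most $C\tau_k^{1/4}$. Summing over $k$ shows that $|\nabla V_0|\leq C$ at time $0$.

The remainder $w=\Rb-V_0$ is bounded and caloric on $\{u<\frac18,\ -\frac18\leq t\leq0\}$. Let $\chi_3$ equal $1$ for $u\leq0$ and be supported in $\{u<\frac18\}$. For large $C$, the function $(t+\frac18)\chi_3^2|\nabla w|^2+Cw^2$ is a subsolution of the heat equation on this region, and it is bounded on the parabolic boundary. Thus $|\nabla w|(x_0,0)\leq C$, which proves (ii).

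For part (iii), let $r=\min\{c,\frac12\rr(x_0,0)\}$. If $c$ is small, the cylinder $Z=B_0(x_0,r)\times[-r^2,0]$ lies in $\{u<\frac34\}$ by (\ref{holder}). The geometry near $Z$ is bounded at scale $r$. So there is a smooth cutoff $\phi$ supported in $Z$, vanishing at time $-r^2$, with $\phi(x_0,0)=1$ and $|\nabla\phi|^2+|\square\phi|\leq Cr^{-2}$. On $Z$ one has $\square|\Rc|^2\leq-2|\nabla\Rc|^2+Cr^{-2}|\Rc|^2$, whence
\[
\square(\phi^2|\Rc|^2)\leq Cr^{-2}|\Rc|^2\,\mathbf 1_Z.
\]
By (\ref{dual}) and Proposition \ref{Morrey}, $|\Rc|^2(x_0,0)\leq C_\theta r^{-2\theta}$. Theorem \ref{Local} is proved.

\section{Finite-time singularities of compact flows\label{Global}}

Let $g(t)$ be as in Theorem \ref{Main}. Choose $\kappa\geq4/T$ with $R\geq-\kappa/2$ at time $0$, hence at all times. By (\ref{JS}), $\Rb\leq A/(T-t)$ for some $A$. By Perelman's monotonicity, there is $Y$ such that $\mu(g(t),\tau)\geq\mu(g(0),t+\tau)\geq-Y$ for all $t<T$ and $\tau\leq T$. Let $\eps$ be given by Theorem \ref{Local}.

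For $x_0\in M$ and $t_0\geq T/2$, put $\ell^2=\eps/\Rb(x_0,t_0)$. Since $\ell^2/\eps\leq T/2$, the flow $\ell^{-2}g(t_0+\ell^2t)$ is $\eps$-normalized. Parts (ii) and (iii) of Theorem \ref{Local} give $|\nabla R|\leq C\Rb^{3/2}$ and estimate (b) at $(x_0,t_0)$. For $t_0\leq T/2$, both hold by compactness. So (b) holds, and $|\nabla\rho|\leq C$ everywhere.

To finish (a), we must compare different times. Part (i) says that $\rho(x_0,t_0)\leq C\rho(x_0,t)$ if $|t-t_0|\leq c\rho(x_0,t_0)^2$. Hence for all $t$,
\begin{equation}
\rho(x_0,t_0)\leq C\bigl(\rho(x_0,t)+|t-t_0|^{1/2}\bigr).\label{time}
\end{equation}
This also holds for $t_0\leq T/2$, since the right side is then bounded away from zero. Next, in the normalized flow, the gradient estimate just proved shows that $\chi_2\Rb$ is $C$-Lipschitz on $M$ and that $\square(\chi_2\Rb)=2\chi_2|\Rc|^2+O(1)$. By (\ref{dual}), (\ref{moment}), (\ref{holder}), and Proposition \ref{Morrey}, it follows that $|\Rb(x_0,0)-\Rb(x_0,-\tau)|\leq C\sqrt\tau$ for small $\tau$. For the original flow, this means that
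\[
|\rho(x,t)-\rho(x,t')|\leq C(t-t')^{1/2}\qquad\text{if }t\geq T/2\text{ and }0\leq t-t'\leq c\rho(x,t)^2.
\]
If instead $t-t'>c\rho(x,t)^2$, then (\ref{time}) bounds both $\rho(x,t)$ and $\rho(x,t')$ by $C(t-t')^{1/2}$. The case $t'\leq t\leq T/2$ follows from smoothness. This proves (a).

For (c), choose $c$ so small that (\ref{codim}) applies after rescaling and that, by (a), $\rho$ is within a factor $2$ of $\rho(x,t)$ on $P(x,t,r)$. Estimate (b) with $\theta=\min\{\frac12,\frac3p\}$ gives
\[
|\Rc|^p\leq C_p\,\Rb(x,t)^p\bigl(1+r^3\rr^{-3}\bigr)\qquad\text{on }P(x,t,r).
\]
Integrating and using (\ref{codim}) proves (c), and with it Theorem \ref{Main}.

\smallskip

It remains to prove Corollary \ref{Cor}. By (a), $\rho(\cdot,t)$ converges uniformly to a continuous function $\rho_T$, and $|\rho-\rho_T|\leq C\sqrt{T-t}$. By (\ref{JS}), $\rho\geq c\sqrt{T-t}$. So $\rho^2$ is comparable to $T-t+\rho_T^2$. In particular, $R$ is bounded near $x$ if and only if $\rho_T(x)>0$. The lower bound involving $d_t(x,\Sigma)$ then follows from $|\nabla\rho|\leq C$.

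Finally, (a) is scale-invariant, and the rescaled $\kappa$ tends to zero along any blow-up sequence. On a connected smooth limit, the rescaled functions $\rho$ therefore either tend to infinity everywhere or converge locally uniformly to $R^{-1/2}$. In the first case $R\equiv0$, so $\Rc\equiv0$ because $\square R=2|\Rc|^2$. In the second case, (a) passes to the limit.

\end{document}
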